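# Isometry groups of spatially compact spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isometry group of a smooth globally hyperbolic spacetime of dimension $n$ with compact Cauchy hypersurfaces is a compact extension of a closed subgroup of the de Sitter group $O^+(1,n)$. We assume no field equation, completeness or analyticity, and the group may be discrete. For non-proper actions such a result was known only for $n=2$. We also show that for $n\ge3$, de Sitter space is the only such spacetime whose isometry group contains a discrete copy of the fundamental group of a closed aspherical $n$-manifold.

## 1. Introduction

A *spacetime* is a connected, time-oriented $C^\infty$ Lorentzian manifold $(M,g)$ of dimension $n\ge2$. It is *spatially compact* if it is globally hyperbolic with compact Cauchy hypersurfaces. The basic example with many isometries is de Sitter space $dS_n=\{\langle p,p\rangle=1\}\subset\mathbb R^{1,n}$, on which $O^+(1,n)=\operatorname{Isom}(\mathbb H^n)$ acts non-properly.

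### Previous results

Monclair [M] posed the problem of classifying non-proper isometry groups of spatially compact spacetimes. He proved that for $n=2$ they embed in finite covers of $PSL_2(\mathbb R)$.

In higher dimension, García-Heveling and Zeghib [GZ] treated spacetimes without observer horizons. There the action is proper, and the time-orientation preserving group is a compact extension of $\{1\}$, $\mathbb Z$ or $\mathbb R$. They describe the non-proper case as largely open. For connected simple Lie groups with finite centre, Kowalsky [K] showed that a non-proper action on any Lorentzian manifold forces local isomorphism with $SO(1,m)$ or $SO(2,m)$.

For *compact* Lorentzian manifolds, which are never globally hyperbolic, the Lie algebra of the isometry group was classified by Adams–Stuck [AS] and Zeghib [Z1]. Assuming a closed compactly generated subgroup of exponential growth, Frances [F] proved that the full group is virtually a compact extension of $PSL_2(\mathbb R)$ or of a Kleinian group.

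### New results

Throughout, $(M,g)$ is spatially compact and $G=\operatorname{Isom}(M,g)$. A continuous homomorphism is *proper* if it has compact kernel and closed image.

**Theorem A.** *There is a proper homomorphism $\rho:G\to O^+(1,n)$.*

Every closed subgroup of $O^+(1,n)$ acts on $dS_n$. So Theorem A classifies closed groups of isometries of spatially compact spacetimes, up to compact kernel, in each dimension.

If $S$ is a Cauchy hypersurface and $f_i\to\infty$ in $G$, we show that $f_iS$ subconverges to a finite union of totally geodesic null hypersurfaces. We call these hypersurfaces *limit horizons*. They form a compact $G$-space $\mathcal L$. Theorem A follows from a more precise statement, in which $\operatorname{Sim}$ denotes the group of Euclidean similarities.

**Theorem B.** *The group $G$ acts properly on the complement of the union of the limit horizons. Exactly one of the following holds.*

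1. *$\mathcal L=\emptyset$. Then $G$ has a proper homomorphism to $\operatorname{Isom}(\mathbb R)$.*
2. *$G$ has a finite orbit in $\mathcal L$. Then $G$ has a proper homomorphism to $\operatorname{Sim}(\mathbb R^{n-1})$.*
3. *$\mathcal L\neq\emptyset$ has no finite orbit, and no limit horizon separates $M$. Then $b_1(M)>0$, and $G$ has a proper homomorphism to $\operatorname{Isom}(\mathbb H^2)$ whose image acts minimally on the circle.*
4. *$\mathcal L\neq\emptyset$ has no finite orbit, and every limit horizon separates $M$. Then there is a proper homomorphism $\rho:G\to O^+(1,n)$, and $\mathcal L$ is equivariantly homeomorphic to the limit set of $\rho(G)$.*

**Theorem C.** *For $n\ge3$ the following are equivalent.*

1. *$M$ is homothetic to $dS_n$.*
2. *$G$ has a discrete subgroup isomorphic to the fundamental group of a closed aspherical $n$-manifold.*
3. *Case 4 of Theorem B holds, and $\mathcal L$ is homeomorphic to the sphere $\mathbb S^{n-1}$.*

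**Corollary D.**

1. *Every discrete subgroup of $G$ is, modulo a finite normal subgroup, a discrete subgroup of $O^+(1,n)$. In particular it is virtually abelian or contains a non-abelian free group.*
2. *Every continuous homomorphism to $G$ from a group with property (T) has relatively compact image.*
3. *The Lie algebra of $G$ embeds in $\mathfrak{so}(1,n)\oplus\mathfrak k$, where $\mathfrak k$ is the Lie algebra of a compact group.*

### Method and credits

The central case is B(4). There any two limit horizons cross, and the scalar product of their canonical null generators is constant along the intersection. We prove that these constants form a Gram matrix of null vectors in $\mathbb R^{1,n}$. The reason is that two colliding horizons produce an isometric reflection of their common limit.

That divergent isometries produce totally geodesic null hypersurfaces goes back to D'Ambra–Gromov [DG] and Zeghib [Z2]. The normalization of generators in §3.1 is used in the theory of non-expanding horizons [AKKL]. The Wronskian in Lemma 6.2 is a variant of one in [HPW]. Section 5 adapts the circle dynamics of [M]. For $n=2$, the results of [M] are finer than ours and need less regularity.

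## 2. Limit horizons

### 2.1. Conventions

By [BS], we may write $M=\mathbb R\times S$, where the first coordinate $t$ has timelike gradient, $\partial_t$ is future timelike, and each slice is a compact connected Cauchy hypersurface. We identify $S$ with $\{t=0\}$.

The Lie group $G$ acts freely and properly on the orthonormal frame bundle (see [GZ, §2]). Let $G^\uparrow$ be the subgroup preserving the time orientation. Properness of an action or a homomorphism can be tested on an open subgroup of finite index.

A *null frame* $(\ell,k,e)$ consists of future null vectors with $g(\ell,k)=-1$ and an orthonormal basis $e$ of their orthogonal complement. We use $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$.

Closed subsets of $M$ carry the compact metrizable topology of Kuratowski convergence.

**Graph principle.** An achronal set is a graph over a subset of $S$. Let closed achronal sets $X_i$ converge to $X$. Suppose they contain $(n-1)$-discs converging smoothly to a disc through $y\in X$ that is transverse to $\partial_t$. Then, over a neighbourhood of the projection of $y$, the sets $X_i$ consist of these discs only.

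If this holds for each $y\in X$, along a subsequence of every subsequence, then $X$ is a smooth hypersurface and the graphs converge in $C^\infty_{\rm loc}$. We say that $X_i\to X$ *smoothly*. If $X$ is null, it is transverse to $S$. Then $X_i\cap S$ is eventually a graph over the compact manifold $X\cap S$, and converges smoothly to it.

### 2.2. Horizons

A *horizon* is a non-empty, closed, connected, achronal, totally geodesic null hypersurface $C\subset M$ such that
$$R(\ell,X)\ell=0,\qquad(\nabla_\ell R)(\ell,X)Y=0\tag{2.1}$$
for all $X,Y\in TC$ and $\ell\in L_C:=(TC)^\perp$.

Two horizons that are tangent at a point are equal. So distinct horizons are transverse wherever they meet. If distinct horizons meet, we say that they *cross*.

The leaves of $L_C$, called *generators*, are inextendible null geodesics. Each meets $S$ exactly once. This defines a submersion
$$\pi_C:C\to\Sigma_C:=C\cap S$$
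onto a compact connected Riemannian $(n-2)$-manifold. Since $C$ is totally geodesic, $g|_C=\pi_C^*(g|_{\Sigma_C})$. By Koszul's formula, $\pi_C$ maps geodesics to geodesics.

The space of horizons is compact, and convergence in it is smooth. Indeed, if $y_i\in C_i$ converge, then $C_i$ contains the exponential image of a ball of fixed size in $T_{y_i}C_i$, and the graph principle applies. The limit is non-empty and connected because its intersection with $S$ is. It follows that crossing is an open condition.

Co-orient $C$ towards the future. Intersection with loops defines a class $[C]\in H^1(M;\mathbb Z)=H^1(S;\mathbb Z)$, which is locally constant in $C$. This class vanishes exactly when $C$ separates $M$. In that case, let $\operatorname{Fut}(C)$ and $\operatorname{Past}(C)$ be the two sides. Future timelike curves cross $C$ positively. Hence future causal curves cannot leave the open set $\operatorname{Fut}(C)$, and past causal curves cannot leave $\operatorname{Past}(C)$.

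For disjoint separating horizons $C,E$, put $\operatorname{sd}(C,E)=1$ if $E\subset\operatorname{Fut}(C)$, and $\operatorname{sd}(C,E)=-1$ otherwise. This function is continuous and $G^\uparrow$-invariant on the set of such pairs.

### 2.3. Limits of Cauchy hypersurfaces

**Proposition 2.1.** *Let $f_i\to\infty$ in $G^\uparrow$, with $f_i^{\pm1}S\to H^\pm$.*

*(a) A point $y$ is in $H^+$ if and only if, along a subsequence, $y=\lim f_ix_i$ with $(x_i)$ bounded.*

*(b) $H^\pm$ is a finite, possibly empty, disjoint union of horizons whose classes add up to zero. The convergence is smooth.*

*(c) Suppose $x_i\to x$ and $y_i=f_ix_i\to y$. After extraction there are convergent null frames $(\ell_i^-,k_i^-,e_i^-)$ at $x_i$ and $(\ell_i^+,k_i^+,e_i^+)$ at $y_i$, and numbers $\lambda_i\to\infty$, with*
$$df_i\,\ell_i^-=\lambda_i^{-1}k_i^+,\qquad df_i\,k_i^-=\lambda_i\ell_i^+,\qquad df_i\,e_i^-=e_i^+.\tag{2.2}$$
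*The limits $\ell^\pm$ are tangent to generators of $H^\pm$.*

*Proof.* The frames come from the Cartan decomposition of $O^+(1,n-1)$. Properness on the frame bundle gives $\lambda_i\to\infty$. For $a,b\in\mathbb R$ and $w\in\mathbb R^{n-2}$ we have, whenever one side is defined,
$$f_i\exp_{x_i}\!\big(a\ell_i^-+w\cdot e_i^-+\lambda_i^{-1}bk_i^-\big)=\exp_{y_i}\!\big(\lambda_i^{-1}ak_i^++w\cdot e_i^++b\ell_i^+\big).\tag{2.3}$$

Take $w=0$, $b=0$, and the bounded sequence $a_i$ for which $\exp_{x_i}(a_i\ell_i^-)\in S$. This gives $y\in H^+$ and proves (a). Taking $a=0$ now shows that $H^+$ contains the exponential image $\Delta$ of a small ball in $(\ell^+)^\perp$.

Given $y\in H^+$, we may choose $x_i\in S$. By the implicit function theorem, there are smoothly convergent functions $a=a_i(w,b)$ on a fixed ball for which the argument of $f_i$ in (2.3) lies in $S$. So $f_iS$ contains discs converging smoothly to $\Delta$.

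By the graph principle, $H^+$ is a smooth hypersurface that coincides with $\Delta$ near $y$. As $y$ is arbitrary, $H^+$ is null and totally geodesic. It is achronal, being a limit of achronal sets. It has finitely many components because $H^+\cap S$ is compact. The same holds for $H^-$, and (c) follows.

The map $df_i^{-1}$ sends $\ell_i^+$ to a vector of size $O(\lambda_i^{-1})$. It sends bounded vectors of $(\ell_i^+)^\perp$ to bounded vectors, and arbitrary bounded vectors to vectors of size $O(\lambda_i)$. Pair either expression in (2.1) with an arbitrary vector, and use the invariance of $R$ and $\nabla R$. The result is a limit of terms of size $O(\lambda_i^{-1})$, so (2.1) holds.

Finally, $S\cap f_iS$ is the co-oriented boundary of $S\cap I^+(f_iS)$ in $S$. So the classes add up to zero. ∎

This proof works with any compact spacelike Cauchy hypersurface in place of $S$.

A *limit horizon* is a component of such a set $H^+$. The sets $H^+$ are the cluster points of $fS$ as $f\to\infty$ in $G^\uparrow$, so they form a closed family. Hence the set $\mathcal L$ of limit horizons is compact. By (a), $\mathcal L$ is $G$-invariant, and $G$ acts properly off the union of the limit horizons. Also, $G$ acts properly on $M$ if and only if $\mathcal L=\emptyset$.

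### 2.4. The proper case

**Proposition 2.2.** *Suppose $fS\cap S=\emptyset$ for some $f\in G^\uparrow$. Then $G$ acts properly on $M$ and has a proper homomorphism to $\operatorname{Isom}(\mathbb R)$.*

*Proof.* We may assume $fS\subset I^+(S)$. For a Cauchy hypersurface $S'$, put
$$v(S')=\int_M(1_{I^-(S')}-1_{I^-(S)})\,d\mathrm{vol}.$$
For $h\in G$ we have $v(hS')=\pm v(S')+v(hS)$, with the minus sign when $h$ reverses time. This defines a continuous homomorphism $G\to\operatorname{Isom}(\mathbb R)$ which sends $f$ to a non-trivial translation. In particular $f^m\to\infty$.

A limit of $f^mS$ as $m\to+\infty$ lies in $\{t\ge0\}$. It contains no inextendible null geodesic, so it is empty by Proposition 2.1. The same argument applies as $m\to-\infty$. Thus the $f$-translates of the compact region $\mathcal R$ between $S$ and $fS$ form a locally finite cover of $M$.

Take a smooth non-decreasing function $\beta$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$, with $\beta'>0$ on $t(\mathcal R)$. The locally finite sum
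$$\tau=\sum_{m\in\mathbb Z}(\beta\circ t\circ f^m-1_{m\ge0})$$
has timelike gradient and satisfies $\tau\circ f=\tau+1$.

Given $h\in G^\uparrow$, let $p$ maximize $\tau\circ h$ on $S$, and choose $m$ with $f^mh(p)\in\mathcal R$. Then $f^mh$ sends the future unit normal of $S$ at $p$ to that of a level set of $\tau$. By properness on frames, $f^mh$ lies in a compact set $K$ independent of $h$. So $G^\uparrow=\langle f\rangle K$, which gives both assertions. ∎

If $\mathcal L=\emptyset$, then either $G$ is compact or Proposition 2.2 applies. This proves B(1).

From now on $\mathcal L\ne\emptyset$. Then $fS\cap S\neq\emptyset$ for all $f\in G^\uparrow$, as in the Calabi–Markus phenomenon for $dS_n$. So the sets $H^\pm$ of Proposition 2.1 are never empty.

## 3. Geometry and dynamics of horizons

### 3.1. Intrinsic data

Let $C$ be a horizon, and let $\ell$ be a future-directed section of $L_C$ with $\nabla_\ell\ell=0$. Write $\nabla_X\ell=\omega(X)\ell$ for $X\in TC$. Then $\omega(\ell)=0$, and $d\omega(\ell,\cdot)=0$ by (2.1). So $\omega$ comes from a 1-form on $\Sigma_C$.

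Multiplying $\ell$ by $e^u$, with $u\in C^\infty(\Sigma_C)$, adds $du$ to $\omega$. By Hodge theory we can make $\omega$ coclosed, and this determines $\ell$ up to a positive constant. Fix the constant by $\int_{\Sigma_C}\log dt(\ell)=0$, and call the results $\ell_C$ and $\omega_C$. By elliptic regularity, they depend continuously on $C$ in the smooth topology.

For $X,Y\in TC$ we have $R(X,Y)\ell\in L_C$. So $R(\ell,X)X$ is orthogonal to $TC$, and we can write
$$R(\ell,X)X=Q_C(X,X)\,\ell.$$
By (2.1), $Q_C$ comes from a quadratic form on $\Sigma_C$.

Each $f\in G$ induces an isometry $\bar f:\Sigma_C\to\Sigma_{fC}$ preserving $\omega$ and $Q$. Moreover
$$f_*\ell_C=\pm\mu(f,C)\,\ell_{fC},$$
where $\mu>0$ is a continuous multiplicative cocycle and the minus sign occurs when $f$ reverses time.

Define operators $P^\pm$ from functions to symmetric 2-tensors on $\Sigma_C$ as follows. Along each geodesic $c(s)$,
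$$(P^\pm u)(\dot c,\dot c)=\Big(\frac d{ds}\pm\omega(\dot c)\Big)^2u+Q(\dot c,\dot c)\,u.\tag{3.1}$$
Put $W_C^\pm=\ker P^\pm$. An element of $W_C^\pm$ is determined by its 1-jet at one point. Hence
$$\dim W_C^\pm\le n-1,$$
and $0$ is a regular value of every non-zero element.

### 3.2. Boost sequences

In the situation of Proposition 2.1, let $C^-$ be a component of $H^-$. Let $\Sigma_i^-$ be the component of $S\cap f_i^{-1}S$ that converges to $\Sigma_{C^-}$. Then $\Sigma_i^+=f_i\Sigma_i^-$ is a component of $S\cap f_iS$. After extraction it converges to $\Sigma_{C^+}$, for a component $C^+$ of $H^+$. We call $(f_i)$ a *boost sequence from $C^-$ to $C^+$*.

The inverses form a boost sequence from $C^+$ to $C^-$. Every divergent sequence in $G^\uparrow$ contains a boost sequence, and every limit horizon occurs both as a $C^-$ and as a $C^+$. Fix a boost sequence for the next two lemmas.

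**Lemma 3.1 (reversal).**

*(a) For large $i$, $f_i^*[C^+]=-[C^-]$.*

*(b) Suppose $C^\pm,E,E'$ are separating horizons with $f_iE\to E'$, $E\cap C^-=\emptyset$ and $E'\cap C^+=\emptyset$. Then*
$$\operatorname{sd}(C^+,E')=-\operatorname{sd}(C^-,E),\qquad\operatorname{sd}(E',C^+)=\operatorname{sd}(E,C^-).$$

*Proof.* Co-orient $\Sigma_i^\pm$ in $S$ towards $I^+(f_i^{\pm1}S)$. These co-orientations converge to those of $\Sigma_{C^\pm}$.

Choose a nowhere vanishing future causal vector field. Its flow gives a diffeomorphism $p_i:S\to f_i^{-1}S$ fixing $\Sigma_i^-$. The diffeomorphism $\Psi_i=f_ip_i$ of $S$ is homotopic in $M$ to $f_i|_S$, and maps $\Sigma_i^-$ to $\Sigma_i^+$. If $z\in S\cap I^+(f_i^{-1}S)$, then $p_i(z)\in I^-(S)$, so $\Psi_i(z)\in I^-(f_iS)$. Thus $\Psi_i$ reverses the co-orientation, which proves (a).

For (b), use a partition of unity to choose the vector field tangent to the generators of $E$. Then $\Psi_i(\Sigma_E)=\Sigma_{f_iE}$. Since $\Psi_i$ exchanges the sides, the first identity follows in the limit. For the second, $\Sigma_i^-$ eventually lies on the same side of $E$ as $C^-$. Apply $f_i$ and pass to the limit. ∎

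**Lemma 3.2 (attraction).** *There are numbers $\lambda_i\to\infty$ such that the following hold for every horizon $D$ crossing $C^-$.*

*(a) If $D_i\to D$, then $f_iD_i\to C^+$.*

*(b) The function $-g(\ell_{C^-},\ell_D)$ is a positive constant $B(C^-,D)$ on $C^-\cap D$, and $\mu(f_i,D)/\lambda_i\to B(C^-,D)$.*

*(c) There is an isometry $j:\Sigma_{C^-}\to\Sigma_D$ with*
$$j\circ\pi_{C^-}=\pi_D\ \text{ on }C^-\cap D,\qquad j^*\omega_D=-\omega_{C^-},\qquad j^*Q_D=Q_{C^-}.$$

We do not assume that every generator of $C^-$ meets $D$.

*Proof.* Along $\Sigma_i^\pm$, choose future null normals $\ell_i^\pm,k_i^\pm$ with scalar product $-1$, such that the direction of $\ell_i^\pm$ converges to $L_{C^\pm}$. Normalize them as in §3.1, so that $\omega_i^\pm=-g(\nabla\ell_i^\pm,k_i^\pm)$ is coclosed and $\ell_i^\pm\to\ell_{C^\pm}$ smoothly.

The map $df_i$ sends null normals to null normals. By Proposition 2.1(c), the vector $df_i\,k_i^-$ tends to infinity and its direction tends to $L_{C^+}$. So for large $i$, the relations (2.2) hold for these normals, with a positive function $\lambda_i$ on $\Sigma_i^-$. Comparing normal connections gives
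$$-\omega_i^-=f_i^*\omega_i^++d\log\lambda_i.$$
Hence $\log\lambda_i$ is harmonic. So $\lambda_i$ is a constant, and it tends to infinity.

It suffices to prove the lemma along a subsequence of each subsequence. We may therefore assume that the isometries $f_i:\Sigma_i^-\to\Sigma_i^+$ converge smoothly to an isometry $\phi:\Sigma_{C^-}\to\Sigma_{C^+}$. Then $\phi^*\omega_{C^+}=-\omega_{C^-}$. Also $\phi^*Q_{C^+}=Q_{C^-}$, because $Q(X,X)=-g(R(\ell,X)X,k)$ is symmetric in $\ell$ and $k$.

Let $p=\exp_x(a\ell_{C^-})\in C^-\cap D$, with $x\in\Sigma_{C^-}$. Choose $x_i\in\Sigma_i^-$ tending to $x$. The generator of $C^-$ is transverse to $D$, so there are $a_i\to a$ with $p_i=\exp_{x_i}(a_i\ell_i^-)\in D_i$. By (2.3), $f_ip_i\to\phi(x)$.

Parallel transport the frames along the geodesic from $x_i$ to $p_i$ and along its image. The relations (2.2) persist, and they give
$$\lambda_i^{-1}df_i\big(\ell_{D_i}(p_i)\big)\longrightarrow-g(\ell_{C^-},\ell_D)(p)\;\ell_{C^+}(\phi(x))\neq0.\tag{3.2}$$
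Any limit of $f_iD_i$ is thus tangent to $C^+$ at $\phi(x)$, and so equals $C^+$. This proves (a).

Now take $D_i=D$. The left side of (3.2) is $\lambda_i^{-1}\mu(f_i,D)\ell_{f_iD}$, and $\ell_{f_iD}\to\ell_{C^+}$. Since $\mu(f_i,D)$ does not depend on $p$, this proves (b).

Finally, the maps $\bar f_i:\Sigma_D\to\Sigma_{f_iD}$ subconverge to an isometry $\psi:\Sigma_D\to\Sigma_{C^+}$ preserving $\omega$ and $Q$. For every $p$ as above, $\psi(\pi_Dp)=\phi(\pi_{C^-}p)$. Take $j=\psi^{-1}\phi$. ∎

Thus $B(C,D)$ and $j$ are defined for all crossing pairs in $\mathcal L$, and
$$B(C,D)=\mu(f,C)\,\mu(f,D)\,B(fC,fD)\qquad(f\in G).\tag{3.3}$$
Lemmas 3.1(a) and 3.2(a) give $[D]=f_i^*[C^+]=-[C^-]$ for large $i$. Hence:
$$\text{crossing limit horizons have opposite classes.}\tag{3.4}$$

## 4. The case of a finite orbit

**Proposition 4.1.** *The stabilizer in $G^\uparrow$ of a horizon $C$ has a proper homomorphism to $\operatorname{Sim}(\mathbb R^{n-1})$.*

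*Proof.* We drop the index $C$. The map $(z,s)\mapsto\exp_z(s\ell)$ identifies $C$ with an open subset of $\Sigma\times\mathbb R$. An element $f$ of the stabilizer acts by
$$(z,s)\mapsto\big(\bar fz,\ \mu(f)s+u_f(\bar fz)\big),\qquad u_f\in C^\infty(\Sigma).$$
So it acts on graphs of functions by $f\cdot\sigma=\mu(f)\,\sigma\circ\bar f^{-1}+u_f$. This is a similarity of ratio $\mu(f)$ for the $L^2$ norm.

For the induced connection on $C$, let $II(\sigma)$ be the restriction of $\operatorname{Hess}(\sigma\circ\pi-s)$ to the graph of $\sigma$, viewed as a tensor on $\Sigma$. To compute it, use the formula for the Lie derivative of a connection:
$$(\mathrm{Lie}_\ell\nabla)(X,X)=\nabla^2_{X,X}\ell+R(\ell,X)X=N_1(X,X)\,\ell,$$
where $N_1=\operatorname{sym}\nabla\omega+\omega\otimes\omega+Q$ is a tensor on $\Sigma$. Thus $\mathrm{Lie}_\ell\operatorname{Hess}s=-N_1$. Also $\operatorname{Hess}s(\ell,\cdot)=-\omega$. It follows that
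$$\operatorname{Hess}s=N_0-sN_1-\omega\otimes ds-ds\otimes\omega$$
for a tensor $N_0$ on $\Sigma$. Therefore
$$II(\sigma)=P^+\sigma-N_0.$$

Use this formula to define $II$ on all of $C^\infty(\Sigma)$. The identity $\bar f^*II(f\cdot\sigma)=\mu(f)II(\sigma)$ holds when the graph of $\sigma$ lies in $C$. Both sides are affine in $\sigma$, so it holds for all $\sigma$.

The operator $(P^+)^*P^+$ is elliptic. Hence the minimizers of $\|II(\sigma)\|_{L^2}$ form a non-empty affine space $A\subset C^\infty(\Sigma)$ parallel to $W^+$. (For $n=2$ we have $A=\mathbb R$.) The space $A$ is invariant and has dimension at most $n-1$.

We claim that $f\mapsto(\mu(f),f|_A)\in\mathbb R_{>0}\times\operatorname{Sim}(A)$ is proper. Suppose the images of $f_i$ are bounded. After extraction, $\bar f_i$, $\mu(f_i)$ and $u_{f_i}$ converge smoothly. So $f_i|_C$ converges to the restriction of a diffeomorphism $F$ of $\Sigma\times\mathbb R$. The open set $F(C)$ lies in the closure of $C$, so $F(p)\in C$ for some $p\in C$. A null frame $(\ell,k,e)$ is determined continuously by $(\ell,e)$. Hence the images under $f_i$ of a null frame at $p$ converge, and $(f_i)$ is bounded. This proves the claim.

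If $\dim A>0$, then $f|_A$ determines $\mu(f)$, and we use $\operatorname{Sim}(A)\subset\operatorname{Sim}(\mathbb R^{n-1})$. Otherwise we use the homotheties of ratio $\mu(f)$. ∎

Case B(2) follows by applying the next lemma to the kernel of the action of $G^\uparrow$ on a finite $G$-orbit.

**Lemma 4.2.** *Let $G_0$ be an open normal subgroup of finite index in a Lie group $G$. If $G_0$ has a proper homomorphism $\rho_0$ to $\operatorname{Sim}(\mathbb R^d)$, $d\ge1$, then so does $G$.*

*Proof.* We first recall why a closed subgroup $\Lambda\subset\operatorname{Isom}(\mathbb R^N)$ acts cocompactly on some invariant affine subspace. For discrete groups this is Bieberbach's theorem [R, §5.4]. In general we use induction on $N$, so we may assume that there is no proper invariant affine subspace.

If the identity component is non-trivial, it is not semisimple. Otherwise it would be compact, and its fixed set would be a proper invariant subspace. So $\Lambda$ has a non-trivial closed connected abelian normal subgroup. The sets of minimal displacement of its elements intersect in a non-empty $\Lambda$-invariant affine subspace, which must be $\mathbb R^N$. Hence this subgroup is a vector space of translations. Divide by it and apply the induction hypothesis.

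*Case 1: $G_0$ acts properly by isometries on $\mathbb R^e$ for some $e\le d$.* By induction of actions, $G$ acts properly on $(\mathbb R^e)^{G/G_0}$. It therefore acts properly and cocompactly on an affine subspace $E$. Then $G_0$ has polynomial volume growth of degree $\dim E$. Its proper action on $\mathbb R^e$ bounds this degree by $e$. So $\dim E\le d$, as required.

*Case 2: $\Lambda=\rho_0(G_0)$ contains a strict contraction $\gamma$.* Take its fixed point as origin. For $h\in\Lambda$, a subsequence of $\gamma^mh\gamma^{-m}$ converges to the linear part of $h$. So $\Lambda=V\rtimes\Lambda_0$, where $\Lambda_0$ is linear and $V$ consists of translations. The closed group $V$ is normalized by $\gamma$, so it is a vector subspace.

If $V=0$, the logarithm of the similarity ratio is proper, and Case 1 applies. Otherwise the restriction of the action to $V$ is still a proper homomorphism, and we may assume $V=\mathbb R^d$.

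Now $\Lambda$ has no non-trivial compact normal subgroup, so $\ker\rho_0$ is normal in $G$. The subgroup $V$ consists of the elements of $\Lambda$ whose conjugacy class has the identity in its closure. So conjugation gives a representation $\lambda:G\to GL(V)$ extending the linear part of $\rho_0$. The representation $|\det\lambda|^{-1/d}\lambda$ is bounded. Hence $\lambda$ acts by similarities for some Euclidean norm.

Let $b:G_0\to V$ be the translation part of $\rho_0$. Choose coset representatives $t_1,\dots,t_m$, and write $ht_j=t_{h(j)}h_j$ with $h_j\in G_0$. The transfer
$$\bar b(h)=\frac1m\sum_j\lambda(t_{h(j)})\,b(h_j)$$
is a continuous cocycle on $G/\ker\rho_0$, and $\bar b(v)=v$ for $v\in V$. So $(\lambda,\bar b)$ is a homomorphism to $\operatorname{Sim}(V)$. It is proper on $V\rtimes\Lambda_0$, hence on $G$. ∎

## 5. Non-separating horizons

Assume that $\mathcal L$ has no finite orbit, and that some limit horizon has class $\alpha\ne0$. We prove B(3), using the following theorem.

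**Convergence group theorem** [T, H, Ga, CJ]. *Let $\Gamma$ be a group of homeomorphisms of the circle. Suppose every sequence in $\Gamma$ has a subsequence that either converges uniformly to a homeomorphism, or converges to a constant locally uniformly off one point. Then $\Gamma$ is conjugate to a subgroup of $PGL_2(\mathbb R)=\operatorname{Isom}(\mathbb H^2)$.*

Only finitely many classes occur in $\mathcal L$. So the stabilizer $G_1$ of $\alpha$ in $G^\uparrow$ is open and of finite index. It has no finite orbit in $\mathcal L$.

**Step 1: an order.** Let $\widetilde M$ be the infinite cyclic cover defined by $\alpha$, with deck generator $T$. Let $\widetilde G_1$ be the group of all lifts of elements of $G_1$. It commutes with $T$.

The cover can be built by cutting $M$ along any horizon of class $\pm\alpha$ and gluing copies in a chain. So each lift $C$ of such a horizon separates $\widetilde M$ into two components. For every point $p$, one component, $\operatorname{Right}(C)$, contains $T^mp$ for $m\gg0$, and the other contains $T^mp$ for $m\ll0$.

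Write $C\prec D$ if $\overline{\operatorname{Right}(D)}\subset\operatorname{Right}(C)$. This is a strict partial order. Since the sides are connected, two distinct lifts are comparable exactly when they are disjoint.

Let $\mathcal X$ and $\mathcal Y$ be the spaces of lifts of limit horizons of class $\alpha$ and $-\alpha$ respectively. By (3.4), each is totally ordered. The signed volume, in the lift of $S$, between $C$ and a fixed lift identifies $\mathcal X$ with a closed periodic subset of $\mathbb R$.

Let $\mathcal X_0\subset\mathcal X$ be the preimage of a $G_1$-minimal subset of $\mathcal X/T$. It is perfect. Collapsing the closures of its gaps gives a continuous non-decreasing surjection
$$x:\mathcal X\to\mathbb R.$$
This map is at most two-to-one on $\mathcal X_0$, and it is equivariant for a minimal action of $\widetilde G_1$ on $\mathbb R$.

The set $\mathcal X_0$ is unique. Indeed, any non-empty closed invariant subset of $\mathcal X$ maps onto $\mathbb R$. It therefore contains the points of $\mathcal X_0$ that bound no gap, and these are dense in $\mathcal X_0$.

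**Step 2: every limit horizon of class different from $\alpha$ crosses a member of $\mathcal X_0/T$.** Those which do not form a compact $G_1$-invariant set $\mathcal B$.

A point of $\widetilde M$ that lies on no member of $\mathcal X_0$ lies strictly between two consecutive members. This gap is a locally constant function of the point. So each member of $\mathcal B$ determines a gap modulo $T$, and by compactness only finitely many such gaps occur. If $\mathcal B\ne\emptyset$, their endpoints give a finite orbit, a contradiction.

By (3.4), all limit horizons therefore have class $\pm\alpha$. By Proposition 2.1(b), each set $H^\pm$ has components of both classes. In particular $\mathcal Y\neq\emptyset$, and we define $y:\mathcal Y\to\mathbb R$ in the same way as $x$.

**Step 3: a circle.** For $D\in\mathcal Y$ put
$$a(D)=\sup\{x(C):C\in\mathcal X,\ C\prec D\},\qquad b(D)=\inf\{x(C):C\in\mathcal X,\ D\prec C\}.$$
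Some limit horizon of class $\alpha$ is disjoint from the projection of $D$. So both numbers are finite, and $a\le b$. The maps $a,b$ are non-decreasing and equivariant.

A non-decreasing equivariant map between two minimal actions on $\mathbb R$ is a homeomorphism. Indeed, its image is dense, and the open set where it is locally constant is invariant, hence empty.

Apply this to the minimum and maximum of $a$ on the fibres of $y$. We obtain homeomorphisms $a_-\le a_+$ with $a_+(v)\le a_-(v')$ for $v<v'$. Hence $a_-=a_+$. The same applies to $b$. So $a$ and $b$ factor through $y$ as increasing homeomorphisms of $\mathbb R$, which we denote by the same letters.

By construction, for $C\in\mathcal X$ and $D\in\mathcal Y$,
$$a(y(D))<x(C)<b(y(D))\ \Longrightarrow\ C\text{ crosses }D\ \Longrightarrow\ a(y(D))\le x(C)\le b(y(D)).\tag{5.1}$$
By Step 2, each $D$ crosses a non-empty open subset of the perfect set $\mathcal X_0$. So $a<b$.

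The homeomorphism $\theta=b\circ a^{-1}$ therefore has no fixed point. It commutes with $\widetilde G_1$. Thus $\widetilde G_1$ acts minimally on the circle $\mathbb T=\mathbb R/\langle\theta\rangle$.

**Step 4: convergence.** Let $f_i\to\infty$ in $G_1$. Extract a boost sequence whose $C^-$ has class $-\alpha$, and let $D\in\mathcal Y$ be a lift of $C^-$. Put $J=(a(y(D)),b(y(D)))$.

By (5.1) and Lemma 3.2(a), the maps $f_i$ send compact subintervals of $J$ uniformly towards the point $x(C^+)$ of $\mathbb R/\langle T\rangle$. So suitable lifts $\tilde f_i$ converge to a constant, locally uniformly on $J$. The interval $J$ projects onto the complement of one point of $\mathbb T$. Hence on $\mathbb T$, the maps $\tilde f_i$ converge to a point $z^+$ locally uniformly off one point.

Since $T$ commutes with the $\tilde f_i$, it fixes $z^+$. By minimality, $T$ acts trivially on $\mathbb T$. So $G_1$ acts continuously on $\mathbb T$, and every divergent sequence has a subsequence that collapses in this way.

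**Step 5: the full group.** By Step 2, $G$ preserves $\{\pm\alpha\}$ and normalizes $G_1$. A lift of an element of $G$ preserves or exchanges $\mathcal X$ and $\mathcal Y$, and it preserves or reverses $\prec$. By uniqueness of the minimal sets, it acts on the disjoint union of the lines $x(\mathcal X)$ and $y(\mathcal Y)$.

By (5.1), the closure of the set of pairs $(x(C),y(D))$ with $C$ crossing $D$ is a strip bounded by the graphs of $a$ and $b$. So every lift preserves the equivalence relation on the two lines generated by $v\sim a(v)\sim b(v)$. The quotient is $\mathbb T$, and the action of $G_1$ extends to $G$.

Since $G_1$ has finite index, every divergent sequence in $G$ has a collapsing subsequence. The convergence group theorem gives a continuous homomorphism $G\to\operatorname{Isom}(\mathbb H^2)$. It is proper because divergent sequences collapse. This proves B(3).

## 6. Separating horizons

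### 6.1. Colliding horizons

Fix a horizon $C$. Near $C$, choose a vector field $\partial_r$ tangent to the slices of $t$, with $g(\partial_r,\ell_C)=-1$ on $C$. Its flow gives coordinates $(p,r)$ near the compact set $C\cap\{|t|\le1\}$. On $C$ we have $r=0$ and $\nabla r=-\ell_C$, and $r$ increases towards the future side. A horizon $D$ close to $C$ is given in $\{|t|\le1\}$ by a graph $r=h_D(p)$.

**Lemma 6.1.** *Let $D_i\neq D_i'$ be horizons converging to $C$, and put $\delta_i=h_{D_i'}-h_{D_i}$. Then $\delta_i/\|\delta_i\|_{C^1}$ is precompact in $C^\infty$. Every limit is constant on generators and defines a non-zero element of $W_C^-$.*

*Proof.* In coordinates, a graph is totally geodesic if and only if it solves a system $\partial^2h=\mathcal F(p,h,\partial h)$, with $\mathcal F$ smooth. So all second derivatives of $\delta_i$ are linear combinations of $\delta_i$ and $\partial\delta_i$, with smoothly convergent coefficients. This gives precompactness, and shows that any limit $\nu$ is a non-zero solution of the linearized system.

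The linearized system is the Jacobi equation for $\nu\partial_r$ along geodesics of $C$, taken modulo $TC$. For $X\in TC$,
$$\nabla_X\partial_r\equiv-\omega(X)\partial_r,\qquad R(\partial_r,X)X\equiv Q(X,X)\partial_r\pmod{TC}.$$
So $(\frac d{ds}-\omega(\dot c))^2\nu+Q(\dot c,\dot c)\nu=0$ along these geodesics.

The graphs are also null. Linearizing $g(\nabla(r-h),\nabla(r-h))=0$ gives
$$2\,d\nu(\ell_C)+\nu\,\partial_rg(\nabla r,\nabla r)=0.$$
On $C$ we have $\partial_rg(\nabla r,\nabla r)=2g(\nabla_{\ell_C}\ell_C,\partial_r)=0$. Hence $\nu$ is constant on generators. ∎

**Lemma 6.2.** *In Lemma 6.1, assume that $D_i,D_i'\in\mathcal L$ and that $\delta_i/\varepsilon_i\to\nu\ne0$ smoothly, for some $\varepsilon_i>0$. Assume that $Z=\{\nu=0\}\subset\Sigma_C$ is non-empty.*

*(a) For large $i$, $D_i$ and $D_i'$ cross at a point of $S$. The function $|d\nu|$ is a constant $m(\nu)>0$ on $Z$, and*
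$$\varepsilon_i^{-2}B(D_i,D_i')\to\tfrac12m(\nu)^2.$$

*(b) $\omega_C=0$, and some isometry of $\Sigma_C$ acts on $W_C^-$ as the $L^2$-orthogonal reflection in $\nu^\perp$.*

*Proof.* (a) Since $0$ is a regular value of $\nu$, each $z\in Z$ is a limit of points $z_i\in D_i\cap D_i'\cap S$.

At $z_i$, the null vectors $n_i=-\nabla(r-h_{D_i})$ and $n_i'=-\nabla(r-h_{D_i'})$ are multiples of $\ell_{D_i}$ and $\ell_{D_i'}$, by factors tending to $1$. Moreover
$$-2g(n_i,n_i')=g(n_i'-n_i,\,n_i'-n_i)=g(\nabla\delta_i,\nabla\delta_i).$$
Since $d\nu(\ell_C)=0$, the value of $g(\nabla\nu,\nabla\nu)$ at $z$ is the squared norm of $d\nu$ on $\Sigma_C$. So $\varepsilon_i^{-2}B(D_i,D_i')\to\frac12|d\nu|^2(z)$. The left side does not depend on $z$, which proves (a).

(b) The isometries $j_i:\Sigma_{D_i}\to\Sigma_{D_i'}$ of Lemma 3.2(c) fix the points $z_i$. They subconverge to an isometry $\iota$ of $\Sigma_C$ which fixes $Z$ pointwise and satisfies $\iota^*\omega=-\omega$ and $\iota^*Q=Q$.

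We show that $d\iota_z$ is the reflection in $T_zZ$. Orient $M$ near $z$. For a future null vector $\ell$, orient $\ell^\perp/\ell$ by the bases $e$ for which $(\ell,k,e)$ is positive when $g(\ell,k)<0$. This orientation is continuous in $\ell$. The differential of $j_i$ at $z_i$ is the identification
$$n_i^\perp/n_i\;\cong\;n_i^\perp\cap n_i'^\perp\;\cong\;n_i'^\perp/n_i'.$$
It reverses these orientations, because $(n_i,n_i',e)$ and $(n_i',n_i,e)$ have opposite signs. So $d\iota_z$ reverses orientation. It fixes the hyperplane $T_zZ$, so it is the reflection.

The function $\nu'=\iota^*\nu$ belongs to $W_C^+$ and has zero set $Z$. Consider the 1-form
$$\eta=\nu\,d\nu'-\nu'\,d\nu+2\nu\nu'\omega.$$
By (3.1), $\eta(\dot c)$ is constant along every geodesic $c$. So $\eta$ is dual to a Killing field. This field vanishes on the hypersurface $Z$, hence everywhere.

The quotient $\nu/\nu'$ extends to a smooth nowhere vanishing function, and $\eta=0$ gives $2\omega=d\log|\nu/\nu'|$. Since $\omega$ is coclosed, $\omega=0$.

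Thus $\iota^*$ is an orthogonal transformation of $W_C^-=W_C^+$. Comparing 1-jets at $z$ gives $\iota^*\nu=-\nu$. For any $w\in W_C^-$, the function $\iota^*w-w$ vanishes on $Z$. Its 1-jet at $z$ is therefore a multiple of that of $\nu$, so $\iota^*w-w\in\mathbb R\nu$. Hence $\iota^*$ is the stated reflection. ∎

### 6.2. Any two limit horizons cross

For the rest of §6, assume that $\mathcal L$ has no finite orbit and that every limit horizon separates $M$.

Write $D<D'$ if $D,D'$ are disjoint, $\operatorname{sd}(D,D')=1$ and $\operatorname{sd}(D',D)=-1$. Equivalently, $\overline{\operatorname{Fut}(D')}\subset\operatorname{Fut}(D)$. Every non-empty compact set of separating horizons has a maximal element for this order: minimize the volume of $\operatorname{Fut}(D)\cap S$.

**Proposition 6.3.** *The action of $G^\uparrow$ on $\mathcal L$ is minimal, and any two distinct limit horizons cross. For each $C\in\mathcal L$, every element of $W_C^-$ has a zero.*

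*Proof.* Let $\mathcal L_0\subset\mathcal L$ be a minimal set for $G^\uparrow$. It is infinite, hence perfect.

*Step 1: nearby members of $\mathcal L_0$ cross.* Suppose $W_C^-$ contains a positive function $u$. Then $W_C^-=\mathbb Ru$. Indeed, for $w\in W_C^-$, the function $w-(\max w/u)u$ has vanishing 1-jet at some point.

In this case, Lemma 6.1 shows that distinct horizons $D,D'$ near $C$ satisfy $h_D<h_{D'}$ on $\Sigma_C$, after relabelling. So $\Sigma_{D'}\subset\operatorname{Fut}(D)$ and $\Sigma_D\subset\operatorname{Past}(D')$. Following generators of $D'$ to the future excludes intersections in $\{t\ge0\}$. Following generators of $D$ to the past excludes them in $\{t\le0\}$. Hence $D<D'$.

Suppose instead that every element of $W_C^-$ has a zero. Then Lemmas 6.1 and 6.2(a) show that distinct limit horizons near $C$ cross, at a point of $S$.

On the perfect set $\mathcal L_0$, these two local behaviours are mutually exclusive, open and invariant. So only one occurs. If it were the first, compactness would make the set of maximal elements of $\mathcal L_0$ finite, giving a finite orbit. So the second occurs. By compactness, any two sufficiently close distinct members of $\mathcal L_0$ cross.

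*Step 2: $\operatorname{sd}$ is symmetric on disjoint pairs in $\mathcal L_0$.* By Step 1 and the openness of crossing, the set $\{(D,D')\in\mathcal L_0^2:D<D'\}$ is closed. Its first projection is closed and invariant, and it omits the maximal elements. So it is empty.

*Step 3: all distinct members of $\mathcal L_0$ cross.* Take any $C^-\in\mathcal L_0$ and a boost sequence $(f_i)$ from $C^-$ to some $C^+$. By Step 1 and Lemma 3.2(a), $C^+\in\mathcal L_0$. We claim that $f_iE\to C^+$ for every $E\in\mathcal L_0\setminus\{C^-\}$.

This is known if $E$ crosses $C^-$. Suppose instead that $E$ is disjoint from $C^-$, and that a subsequence of $f_iE$ converges to $E'\neq C^+$. If $E'$ crossed $C^+$, then Lemma 3.2(a) for the inverses would give $E=f_i^{-1}(f_iE)\to C^-$, which is false. So $E'$ is disjoint from $C^+$. Now Lemma 3.1(b) contradicts Step 2. This proves the claim.

Given distinct $D,D'\in\mathcal L_0$, choose $C^-$ different from both. Then $f_iD$ and $f_iD'$ become close, so they cross. Hence $D$ and $D'$ cross.

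*Step 4: $\mathcal L=\mathcal L_0$.* The set $\mathcal B$ of limit horizons crossing no member of $\mathcal L_0$ is closed, invariant and disjoint from $\mathcal L_0$. Suppose $E\in\mathcal B$.

With $(f_i)$ as in Step 3, extract so that $f_iE\to E'\in\mathcal B$. For $D\in\mathcal L_0\setminus\{C^-\}$ close to $C^-$, and for large $i$,
$$\operatorname{sd}(C^-,E)=\operatorname{sd}(D,E)=\operatorname{sd}(f_iD,f_iE)=\operatorname{sd}(C^+,E').$$
This contradicts Lemma 3.1(b). So $\mathcal B=\emptyset$.

Finally, given $C\in\mathcal L$, take a boost sequence $(f_i)$ from some $C'$ to $C$. The horizon $C'$ crosses some $D\in\mathcal L_0$. Hence $C=\lim f_iD\in\mathcal L_0$. ∎

Put $B(C,C)=0$. Then $B$ is defined on all of $\mathcal L\times\mathcal L$. It is continuous off the diagonal by transversality. It is continuous at the diagonal because nearby horizons cross at a point of $S$, where their generators are close.

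### 6.3. The Lorentzian form

**Proposition 6.4.** *There are future null vectors $\xi_D\in\mathbb R^{1,n}$, for $D\in\mathcal L$, such that $\langle\xi_D,\xi_{D'}\rangle=-B(D,D')$.*

*Proof.* Fix a boost sequence from $C^-$ to $C^+$, and use the coordinates of §6.1 around $C^+$. Put $W=W^-_{C^+}$, with the $L^2$ norm.

Let $D\neq D'$ belong to $\mathcal L\setminus\{C^-\}$. By Proposition 6.3 and Lemma 3.2, both $f_iD$ and $f_iD'$ tend to $C^+$. By (3.3) and Lemma 3.2(b),
$$\lambda_i^2B(f_iD,f_iD')\longrightarrow\beta(D,D'):=\frac{B(D,D')}{B(C^-,D)\,B(C^-,D')}>0.\tag{6.1}$$

Put $\delta_i=h_{f_iD'}-h_{f_iD}$. By Lemmas 6.1 and 6.2(a), the ratio $B(f_iD,f_iD')/\|\delta_i\|_{C^1}^2$ stays in a compact subset of $(0,\infty)$. By (6.1), so does $\lambda_i\|\delta_i\|_{C^1}$. Hence $\lambda_i\delta_i$ is precompact. Each of its limits is a non-zero $\nu\in W$ to which Lemma 6.2 applies, with $\frac12m(\nu)^2=\beta(D,D')$.

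Fix $D_0\ne C^-$ in $\mathcal L$ and a non-principal ultrafilter $\mathcal U$. Define
$$u_D=\lim_{\mathcal U}\lambda_i\,(h_{f_iD}-h_{f_iD_0})\in W.$$
The map $D\mapsto u_D$ is injective. Call the vectors $u_{D'}-u_D$ with $D\ne D'$ *roots*. Each root satisfies the conclusions of Lemma 6.2, and
$$\tfrac12m(u_{D'}-u_D)^2=\beta(D,D').$$

We claim that $m(\nu)/\|\nu\|$ is the same for all roots $\nu$. Let $V$ be their span. The claim is clear if $\dim V=1$, so assume $\dim V\ge2$. Let $K\subset O(V)$ be the closed group generated by the reflections along the roots.

An infinite non-collinear set of points determines infinitely many directions. So $K$ is infinite.

The group $K$ is also irreducible. Indeed, if $V'$ is an invariant subspace, each root lies in $V'$ or in $V'^\perp$. If the root $u_D-u_{D_0}$ lay in $V'$ and the root $u_{D'}-u_{D_0}$ in $V'^\perp$, then the root $u_{D'}-u_D$ would lie in neither. So one of the two subspaces contains all roots.

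By Eaton and Perlman [EP], an infinite irreducible closed subgroup of $O(V)$ that is topologically generated by reflections equals $O(V)$. So $K=O(V)$. By Lemma 6.2(b) and the compactness of $\operatorname{Isom}(\Sigma_{C^+})$, every element of $K$ is induced by an isometry of $\Sigma_{C^+}$. Isometries preserve $m$, and the claim follows.

After rescaling the norm of $W$, we therefore have
$$\beta(D,D')=\tfrac12\|u_D-u_{D'}\|^2.$$
Give $\mathbb R\oplus W\oplus\mathbb R$ the Lorentzian form $\langle(a,u,b),(a',u',b')\rangle=u\cdot u'-ab'-a'b$. Since $\dim W\le n-1$, this space embeds isometrically in $\mathbb R^{1,n}$. The vectors
$$\xi_{C^-}=(0,0,1),\qquad\xi_D=B(C^-,D)\,\big(1,\ u_D,\ \tfrac12\|u_D\|^2\big)$$
have the required scalar products. ∎

**Proof of B(4).** The span $\mathbb V$ of the $\xi_D$ contains two independent null vectors, so it is Lorentzian. By (3.3), the assignment
$$\rho(f)\,\xi_D=\mu(f,D)\,\xi_{fD}$$
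preserves scalar products. Since $\mathbb V$ is non-degenerate, it extends to an element of $O^+(\mathbb V)\subset O^+(1,n)$.

The cocycle identity for $\mu$ makes $\rho$ a homomorphism. The continuity of $B$ implies that of $D\mapsto\xi_D$, and hence that of $\rho$.

Let $f_i\to\infty$ in $G^\uparrow$, and extract a boost sequence from some $C^-$ to some $C^+$. For $D\ne C^-$, Lemma 3.2 gives $\mu(f_i,D)\to\infty$ and $\xi_{f_iD}\to\xi_{C^+}\ne0$. So $\rho(f_i)\to\infty$, and $\rho$ is proper.

The map $D\mapsto[\xi_D]$ embeds $\mathcal L$ equivariantly in $\partial\mathbb H^n$. Its image is infinite, closed and invariant, so it contains the limit set of $\rho(G)$. The limit set is non-empty because $\rho(G)$ is not compact. By minimality the two sets are equal. ∎

This completes the proof of Theorem B. The groups $\operatorname{Isom}(\mathbb R)$, $\operatorname{Sim}(\mathbb R^{n-1})$ and $\operatorname{Isom}(\mathbb H^2)$ are closed subgroups of $O^+(1,n)$, so Theorem A follows.

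## 7. Rigidity and corollaries

**Proof of Theorem C.** The implication (1)⇒(2) holds because closed hyperbolic $n$-manifolds exist.

Assume (2), and call the subgroup $\Gamma$. It is torsion-free, so $\rho$ embeds it discretely in $O^+(1,n)$. The manifold $\mathbb H^n/\rho(\Gamma)$ has non-zero $n$-th homology modulo $2$, so it is closed. Thus $\rho(G)$ has full limit set. It fixes no point at infinity and preserves no proper totally geodesic subspace. Only case B(4) is possible, and (3) follows.

Assume (3). The space $\mathcal P=\{(C,z):C\in\mathcal L,\ z\in\Sigma_C\}$ is a fibre bundle over $\mathbb S^{n-1}$, trivialized by the graphs $h_D$. It is a closed topological manifold of dimension $2n-3$.

The null lines in $TM|_S$ form an $\mathbb S^{n-2}$-bundle $\mathcal N$ over $S$. This is a connected manifold of the same dimension. The map $\mathcal P\to\mathcal N$ sending $(C,z)$ to $(L_C)_z$ is continuous and injective. By invariance of domain it is a homeomorphism.

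So every null geodesic is a generator of a limit horizon. Hence $g(R(\ell,X)X,\ell)=0$ for all null $\ell$ and all $X\perp\ell$. By [O, Proposition 8.28] and Schur's lemma, $M$ has constant curvature $\kappa$.

By §6, $\omega_C=0$ and $W_C^-$ contains a non-constant function $\nu$. It satisfies $\operatorname{Hess}\nu=-\kappa\nu g$ on the compact manifold $\Sigma_C$, so $\kappa>0$. Rescale so that $\kappa=1$.

The two fibrations of $\mathcal P\cong\mathcal N$ show that $\pi_1(S)$ is a quotient of $\pi_1(\Sigma_C)$. For $n\ge4$, the manifold $\Sigma_C$ has curvature $1$, so its fundamental group is finite. For $n=3$, $S$ is a closed surface with cyclic fundamental group. In both cases $\pi_1(M)$ is finite.

Consider the developing map from the universal cover $\widetilde M$ to $dS_n=\mathbb R\times\mathbb S^{n-1}$. Each slice of $\widetilde M$ is compact and spacelike. Its projection to $\mathbb S^{n-1}$ is a covering, so it develops bijectively onto a graph, which is a Cauchy hypersurface. These graphs increase strictly with $t$. Thus $\widetilde M$ is identified with an open set $\Omega\subset dS_n$ that is a union of increasing graphs. Isometries of $\Omega$ extend to $dS_n$.

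For a null vector $\xi$, the connected hypersurface $H_\xi=\xi^\perp\cap dS_n$ meets the lift $\widetilde S$ of $S$. Near an intersection point it coincides with a lift of a limit horizon of $M$. So there are isometries $\tilde f_i\to\infty$ of $\Omega$ such that the limit of $\tilde f_i\widetilde S$ in $dS_n$ contains an open piece of $H_\xi$. By Proposition 2.1 applied in $dS_n$, this limit contains all of $H_\xi$. Hence $H_\xi\subset\overline\Omega$.

The hypersurfaces $H_\xi$ cover $dS_n$, so $\Omega$ is dense. A point outside $\Omega$ would lie above all the graphs or below all of them. Its chronological future or past would then miss $\Omega$. Therefore $\Omega=dS_n$.

Finally, each $H_\xi$ projects onto an embedded horizon of $M$. Distinct hypersurfaces $H_\xi$ cross, so a deck transformation must preserve every $H_\xi$. It also preserves the time orientation, so it is the identity. Hence $M=dS_n$. ∎

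**Proof of Corollary D.** Statement (1) follows from Theorem A, since a discrete subgroup of $O^+(1,n)$ is finitely generated and virtually abelian, or contains a non-abelian free group.

Statement (2) follows because groups with property (T) have bounded orbits on $\mathbb H^n$ [BHV, §2.7].

For (3) we go through the cases of Theorem B.

- In case 1, the identity component of $G$ acts on the compact group $\ker\rho$ by inner automorphisms. So the Lie algebra is $\mathfrak k$ or $\mathbb R\oplus\mathfrak k$.
- In case 2, the identity component stabilizes a horizon $C$. The proof of Proposition 4.1 embeds this stabilizer in $\operatorname{Sim}(\mathbb R^{n-1})\times\operatorname{Isom}(\Sigma_C)$, since an isometry is determined by its restriction to $C$.
- In cases 3 and 4, the image of $G$ is a closed subgroup of some $\operatorname{Isom}(\mathbb H^d)$, $2\le d\le n$, with no fixed point at infinity and no proper invariant totally geodesic subspace. Such a subgroup is discrete or open [CG]. So the Lie algebra is $\mathfrak k$ or $\mathfrak{so}(1,d)\oplus\mathfrak k$. ∎
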